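# Optimal convergence rates in the homogenization of quasicrystals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study elliptic systems of order $2m$ with bounded measurable almost-periodic coefficients and show that the correctors equidistribute at the same power rate as local functions of the coefficients. No smoothness and no smallness of the contrast is required. For cut-and-project quasicrystals with polytopal windows in dimension $d\ge2$, this gives the optimal $O(\varepsilon)$ convergence rate in $H^{m-1}$ for almost every lattice, and for all algebraic data without parallel independent frequencies. The Penrose, Ammann–Beenker and icosahedral tilings are critical. On them the rate is $O(\varepsilon|\log\varepsilon|)$, and it is $O(\varepsilon)$ if the composite is centrosymmetric. An example on the Penrose tiling shows that a logarithmic loss does occur without this symmetry.

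## 1 Introduction

Fix a bounded Lipschitz domain $\Omega\subset\mathbb R^d$. This paper concerns the Dirichlet problem
$$\mathcal L_\varepsilon u_\varepsilon=f\ \text{ in }\Omega,\qquad u_\varepsilon-g\in H^m_0(\Omega;\mathbb R^n),\qquad \mathcal L_\varepsilon=D^*A(x/\varepsilon)D.\tag{1.1}$$
Here $f\in H^{-m}$, $g\in H^m$, $D=\nabla^m=(\partial^\alpha)_{|\alpha|=m}$, and $D^*$ is the formal adjoint of $D$. The tensor $A$ is real and measurable, and for some $\mu>0$,
$$\|A\|_\infty\le1/\mu,\qquad \int AD\varphi\cdot D\varphi\ge\mu\int|D\varphi|^2\quad\text{for all }\varphi\in C_c^\infty(\mathbb R^d;\mathbb R^n).\tag{1.2}$$
If $A$ is almost-periodic in the sense of Weyl ($A\in APW^2$), then $u_\varepsilon$ converges to the solution $u_0$ of the same problem for an operator $\mathcal L_0=D^*\widehat AD$ with constant coefficients [23]. We want the speed of convergence when $A$ describes a quasicrystal, for instance a composite whose two phases fill the thick and the thin rhombi of a Penrose tiling.

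The quantitative theory began with Kozlov [14], who obtained the $O(\varepsilon)$ rate for smooth quasiperiodic coefficients with Diophantine frequencies. Uniformly almost-periodic coefficients were treated by Shen [18] and by Armstrong and Shen [3]. Armstrong, Gloria and Kuusi [1] constructed bounded correctors by means of moduli $\rho_k$ built from higher-order differences of $A$. Shen and Zhuge [19] carried this over to $APW^2$. Xu and Niu [23] treated systems of order $2m$ and obtained the $O(\varepsilon)$ rate when $\rho_k(L,L)\le CL^{-\theta}$ for some $\theta>m$. Recently Niu, Wang, Xu and Zhuge [16] found the optimal growth of correctors for quasiperiodic coefficients that are Hölder continuous on the torus.

All these conditions express some smoothness of $A$ on its hull, and a quasicrystal has jumps there. In the Penrose composite, the best translate within distance $L$ generally still differs from a given translate on a set of density about $1/L$. This limits the decay of $\rho_k(L,L)$ to $L^{-1/2}$, and the earlier methods give only a rate $\varepsilon^c$, with $c$ tied to the Meyers exponent. For qualitative results on quasicrystals see [5, 6]. Apart from laminates, we know of no earlier optimal rate for such media, even for $-\operatorname{div}(a\nabla)$.

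We replace smoothness by equidistribution. Let
$$\|F\|_{S^p_R}=\sup_x\Big(\frac1{|B_R|}\int_{B(x,R)}|F|^p\Big)^{1/p},\qquad\Delta_{yz}F=F(\cdot+y)-F(\cdot+z).$$
Of the modulus of almost-periodicity we require only that, for some arbitrarily small $\theta>0$,
$$\sup_y\inf_{|z|\le L}\|\Delta_{yz}A\|_{S^2_L}\le C_0L^{-\theta}\qquad(L\ge1).\tag{1.3}$$
This implies $A\in APW^2$. Fix a radial Schwartz function $\phi$ with $\hat\phi=1$ on $B_{1/2}$ and $\hat\phi=0$ outside $B_1$. Put $\phi_R=R^{-d}\phi(\cdot/R)$ and $P_RF=\phi_R*F$.

**Definition 1.1.** An *observable* supported in a bounded set $E$ is a real function $\Phi$ of a coefficient field that depends only on its restriction to $E$, and for which $F_\Phi(x)=\Phi(A(x+\cdot))$ is bounded and measurable. It is *even* if it is unchanged when the field is reflected by $x\mapsto-x$. We consider two conditions, each for all $R\ge1$.

**(S$_\beta$)** For some $\kappa$ and all observables supported in a union of $\mathsf n$ unit balls, wherever these are placed,
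$$\operatorname{osc}P_RF_\Phi\le C_0\,\mathsf n^\kappa R^{-\beta}\sup|F_\Phi|.$$

**(L$_\beta$)** For all even observables supported in $B_\ell$, $\ell\ge1$,
$$\operatorname{osc}P_RF_\Phi\le C_0(\ell/R)^\beta\sup|F_\Phi|.$$

Neither condition involves the differential equation, and both pass to the adjoint $A^*$. Our first theorem transfers them to the correctors.

**Theorem 1.1.** *Let $A$ satisfy (1.2) and (1.3). Then $D^*A(I+D\chi)=0$ has a solution in $\mathbb R^d$ such that $\Psi=D\chi$ is the limit in $S^2_1$ of the corresponding derivatives of the approximate correctors. Let $q=A(I+\Psi)-\widehat A$. The estimate*
$$\|P_R\Psi\|_\infty+\|P_Rq\|_\infty\le CR^{-\gamma}\qquad(R\ge1)\tag{1.4}$$
*holds*

*(i) for every $\gamma<\beta$, if $A$ satisfies* (S$_\beta$);

*(ii) for $\gamma=\beta$, if $A$ satisfies* (L$_\beta$) *and $0<\beta<2m$.*

*The constant depends only on $d,m,n,\mu,\gamma$ and the constants in the hypotheses. When (1.4) holds, $\chi$ can be chosen with $\|\nabla^l\chi\|_{S^2_1}<\infty$ for all $0\le l\le m$ with $l>m-\gamma$. In particular, the correctors are bounded in $S^2_1$ if $\gamma>m$.*

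**Theorem 1.2.** *Assume (1.2) and (1.3), and that (1.4) holds for $A$ and $A^*$ with some $\gamma>0$. Suppose that $\partial\Omega$ is smooth or that $A=A^*$. If $u_0\in H^{m+1}(\Omega)$ and $0<\varepsilon<1$, then*
$$\|u_\varepsilon-u_0\|_{H^{m-1}(\Omega)}\le C\,\mathcal E(\varepsilon)\|u_0\|_{H^{m+1}(\Omega)},\qquad\mathcal E(\varepsilon)=\begin{cases}\varepsilon^\gamma,&\gamma<1,\\ \varepsilon\log(2/\varepsilon),&\gamma=1,\\ \varepsilon,&\gamma>1.\end{cases}\tag{1.5}$$

The threshold for the optimal rate is thus $1$ for every $m$. Below, "rate" refers to (1.5), under these assumptions on $\Omega$ and $u_0$.

We turn to quasicrystals (see [4] for background). Let $\Lambda\subset\mathbb R^d\times\mathbb R^N$ be a lattice with points $\lambda=(\lambda',\lambda'')$, and suppose that the projection $\Lambda''$ is dense in $\mathbb R^N$. Equivalently, $k\mapsto k'$ is injective on the dual lattice $\Lambda^*$. The vectors $k'$ are the *frequencies*. Take a constant tensor $A_0$, finitely many compactly supported $a_j\in L^\infty$, and convex polytopes $W_j\subset\mathbb R^N$ with nonempty interior. Set
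$$\mathbf A(x,y)=A_0+\sum_j\sum_{\lambda\in\Lambda}a_j(x-\lambda')\,1_{W_j}(y-\lambda'').\tag{1.6}$$
Call $y$ *regular* if no point $y-\lambda''$ lies on a hyperplane containing a facet of some $W_j$. A *polytopal quasicrystal* is a field $A=\mathbf A(\cdot,y_0)$, with $y_0$ regular, that satisfies (1.2).

**Theorem 1.3.** *Let $A$ be a polytopal quasicrystal.*

*(i) Fix the directions of the facets. For almost every $\Lambda$, and for all choices of the remaining data, (1.4) holds for every $\gamma<d$. Hence the rate is $O(\varepsilon)$ if $d\ge2$, and the correctors are bounded if $d>m$.*

*(ii) Suppose that $\Lambda$ and suitable normals to the facets have algebraic coordinates. Let $d_*\ge1$ be the least dimension of a subspace of $\mathbb R^d$ containing infinitely many frequencies of length at most one. Then (1.4) holds for every $\gamma<d_*$. Hence the rate is always $O(\varepsilon^{1-\sigma})$ for every $\sigma>0$. It is $O(\varepsilon)$ if no two rationally independent frequencies are parallel.*

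The classical tilings have $d_*=1$ and need a finer analysis. We call a polytopal quasicrystal *quadratic* if $N=d$ and there is a real quadratic field $\mathbb K$, with conjugation $\star$, for which the following holds in suitable linear coordinates on the two factors:

- $\Lambda=\{(\lambda,\lambda^\star):\lambda\in M\}$ for a finitely generated subgroup $M\subset\mathbb K^d$ of rank $2d$;
- every facet lies in a hyperplane $\nu\cdot(y-\lambda'')=0$ with $\nu\in\mathbb K^d$ and $\lambda\in\Lambda$.

We call it *centrosymmetric* if $\mathbf A(-x,-y)=\mathbf A(x,y)$ a.e. Putting a fixed measurable field on each type of tile of a Penrose, Ammann–Beenker or icosahedral tiling gives a quadratic quasicrystal. It is centrosymmetric if each field is even about the centre of its tile, for example constant (Section 7.2).

**Theorem 1.4.** *Let $A$ be a quadratic quasicrystal.*

*(i) Estimate (1.4) holds with $\gamma=1$, and the rate is $O(\varepsilon\log(2/\varepsilon))$.*

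*(ii) If $A$ is centrosymmetric, then (1.4) holds for every $\gamma<2$. The rate is $O(\varepsilon)$, and for $m=1$ the correctors are bounded.*

*(iii) Let $b$ be the indicator function of the union of small equal discs centred at the vertices of index one of a Penrose tiling. Let $\mathcal L_1=-\operatorname{div}((1+tb)\nabla)$, with $t\ne0$ real and small. Then, for $f=0$, a suitable linear $g$ and all small $\varepsilon$,*
$$\|u_\varepsilon-u_0\|_{L^2(\Omega)}\ge c\,\varepsilon|\log\varepsilon|^{1/2}.$$

We do not determine the exact power of the logarithm in the worst case; it lies between $1/2$ and $1$.

The proofs are organized as follows. Section 2 introduces the polarization operators $\mathcal T_T$, which are the T-matrices of the theory of composites [24] with a massive term. Section 3 contains the main idea. The Neumann series in the contrast (used in [7] for weakly random media) is replaced by a series in $\mathcal T_r$, with $r=T^\sigma$. By homogenization, $\mathcal T_r$ is small on slowly varying fields. Therefore a number of terms *independent of $T$* gives $\mathcal T_T$ to any polynomial accuracy, at any contrast. Each term is an average of observables of polynomially small size, and Theorem 1.1(i) follows in Section 4. For part (ii) we sum the increments between consecutive scales, a device inspired by the stochastic theory [2, 10].

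Section 5 proves Theorem 1.2 by a two-scale expansion with one smoothing length for each frequency band, and the duality method of [21] as used in [19, 23]. Section 6 verifies (S$_\beta$). Its lattice point estimates follow known methods [9, 20]; related discrepancy bounds are in [12, 13]. Section 7 verifies (L$_\beta$) and gives the counterexample. The quantities cancelled there by central symmetry are Hadwiger invariants, familiar from bounded remainder sets [11].

Throughout, $C$ and $c$ are positive constants independent of $\varepsilon$ and of the scales, and $\langle F\rangle$ is the mean value of $F$.

## 2 Approximate correctors and polarization operators

We abbreviate $\|F\|_{(r)}=\|F\|_{S^2_r}$, and use the same symbol for the norm of an operator on this space. Convolution with a kernel $K$ has norm at most $\|K\|_{L^1}$. For $r\le R$,
$$\|F\|_{(R)}\le C\|F\|_{(r)}\le C(R/r)^{d/2}\|F\|_{(R)},\qquad\|P_sF\|_\infty+s\|\nabla P_sF\|_\infty\le C\|F\|_{(s)}.\tag{2.1}$$
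In Sections 2–4 the scales $r,s,t,u,T,R$ belong to $\{1,2,4,\dots\}$, and $[a]$ is the largest power of $2$ not exceeding $a$. Note that $P_sP_{s'}=P_s$ if $s\ge2s'$. Put $Q_1=1-P_1$ and $Q_s=P_{s/2}-P_s$ for $s\ge2$. Then $\sum_{s'\le s}Q_{s'}=1-P_s$ and $P_{2s}Q_s=0$.

We recall some facts from [23, Sections 2 and 4]. If the $f_\alpha$ are uniformly locally in $L^2$, the equation $(\mathcal L_1+T^{-2m})w=\sum_{|\alpha|\le m}\partial^\alpha f_\alpha$ has a unique solution that is uniformly locally in $H^m$. Conjugating the operator by a slowly varying exponential gives, for every $x_0$,
$$\sum_{j\le m}T^{2j-2m}\int|\nabla^jw|^2e^{-c|x-x_0|/T}\le C\sum_{|\alpha|\le m}T^{2m-2|\alpha|}\int|f_\alpha|^2e^{-c|x-x_0|/T}.\tag{2.2}$$
The approximate corrector solves $(\mathcal L_1+T^{-2m})\chi_T=-D^*A$. For $A\in APW^2$ we have $D\chi_T\in APW^2$ and $\langle A(I+D\chi_T)\rangle\to\widehat A$. The tensor $\widehat A$ satisfies (1.2) with a constant depending on $\mu$, and $\widehat{A^*}=\widehat A^{\,*}$. Finally, there is $p\in(2,\infty)$ such that
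$$\|D\chi_T\|_{S_T^{2p/(p-2)}}\le C,\qquad\|\Delta_{yz}D\chi_T\|_{(T)}\le C\|\Delta_{yz}A\|_{S^p_T}.$$

Let $A^\circ=A-\widehat A$. Define the *polarization operator* by
$$\mathcal T_Th=A^\circ(h+Dw),\qquad\text{where}\quad(\mathcal L_1+T^{-2m})w=-D^*A^\circ h,\tag{2.3}$$
and set $\tau_T=\mathcal T_TI=A^\circ(I+D\chi_T)$. The facts above give $\|\mathcal T_T\|_{(T)}\le C$, $\langle\tau_T\rangle\to0$, and
$$\|\Delta_{yz}\tau_T\|_{(T)}+\|\Delta_{yz}D\chi_T\|_{(T)}\le C\|\Delta_{yz}A\|_{(T)}^{2/p}.\tag{2.4}$$

Let $\Gamma_T=D(\mathcal L_0+T^{-2m})^{-1}D^*$. The equation in (2.3) can be written as $(\mathcal L_0+T^{-2m})w=-D^*\mathcal T_Th$. Thus $Dw=-\Gamma_T\mathcal T_Th$, and in particular $D\chi_T=-\Gamma_T\tau_T$. For any $r$ and $T$,
$$\mathcal T_T=\mathcal T_r-\mathcal T_r(\Gamma_T-\Gamma_r)\mathcal T_T=\mathcal T_r-\mathcal T_T(\Gamma_T-\Gamma_r)\mathcal T_r.\tag{2.5}$$
To see this, let $F=\mathcal T_Th$, $h'=h-(\Gamma_T-\Gamma_r)F$ and $w'=-(\mathcal L_0+r^{-2m})^{-1}D^*F$. Then $F=A^\circ(h'+Dw')$, so $(\mathcal L_1+r^{-2m})w'=-D^*A^\circ h'$. Hence $F=\mathcal T_rh'$, which is the first identity. Exchanging $r$ and $T$ gives the second.

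The operator $K_T=\Gamma_{2T}-\Gamma_T$ has symbol $\mathsf k(T\xi)$, where $\mathsf k$ is a smooth symbol of order $-2m$ with $\mathsf k(0)=0$. A dyadic decomposition of the symbol shows that $K_T$ is a convolution, with
$$\|K_T\|_{L^1}\le C,\qquad\int K_T=0,\qquad\|(1-P_s)K_T\|_{L^1}\le C(s/T)^{2m}.\tag{2.6}$$
Consequently $\|\Gamma_T\|_{(1)}\le C\log2T$, and for $r\le T$,
$$\|\Gamma_T-\Gamma_r\|_{L^1}\le C\log2T,\qquad\|(1-P_s)(\Gamma_T-\Gamma_r)\|_{L^1}\le C(s/r)^{2m}.\tag{2.7}$$

**Lemma 2.1.** *For $\ell\ge T$ there is a linear operator $\mathcal T_{T,\ell}$ with*
$$\|\mathcal T_{T,\ell}-\mathcal T_T\|_{(T)}\le Ce^{-c\ell/T}.$$
*The restriction of $\mathcal T_{T,\ell}h$ to a set depends only on $A$ and $h$ in the $3\ell$-neighbourhood of that set. With $\widehat A$ kept fixed, the construction commutes with translations and with $x\mapsto-x$.*

*Proof.* Let $w_y\in H^m_0(B(y,2\ell))$ solve the equation in (2.3) in this ball. Define $\mathcal T_{T,\ell}h(x)$ as the average of $A^\circ(x)(h(x)+Dw_y(x))$ over $y\in B(x,\ell)$. Locality and covariance are clear.

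The function $v=w-w_y$ solves the homogeneous equation in $B(y,2\ell)$, and the energy estimates give
$$\sum_{j\le m}T^{j-m}\|\nabla^jv\|_{L^2(B(y,2\ell))}\le C\ell^{d/2}\|h\|_{(T)}.$$
Multiply $v$ by a cutoff on the scale $\ell$ that is supported in $B(y,2\ell)$ and equals $1$ on $B(y,3\ell/2)$. The product solves the equation in $\mathbb R^d$, with data supported at distance at least $\ell/2$ from $B(y,\ell)$. By (2.2),
$$\|Dv\|_{L^2(B(y,\ell))}\le CT^{d/2}e^{-c\ell/T}\|h\|_{(T)}.$$
Averaging in $y$ completes the proof. ∎

## 3 A finite expansion of the polarization operators

In this section we assume only (1.2) and (1.3).

**Lemma 3.1.** *There is $a\in(0,1/2)$ such that $\|P_u\tau_t\|_\infty\le Ct^{-a}$ for $u=[t^{1-a}]$.*

*Proof.* Given $y$, choose $z$ by (1.3) with $L=t^{1/2}$. Compare the values of $P_u\tau_t$ at $y$ and $z$ by (2.4), and those at $z$ and $0$ by the gradient bound in (2.1). This gives
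$$|P_u\tau_t(y)-P_u\tau_t(0)|\le C(t/u)^{d/2}\big(L^{-2\theta/p}+L/u\big)\le Ct^{-a},$$
provided $a$ is small. By (2.6),
$$\|K_t\tau_t\|_{(t)}\le C\operatorname{osc}P_u\tau_t+C(u/t)^{2m}\le Ct^{-a}.$$
Since $\tau_{2t}-\tau_t=-\mathcal T_{2t}K_t\tau_t$, we get $|\langle\tau_{2t}\rangle-\langle\tau_t\rangle|\le Ct^{-a}$. As $\langle\tau_t\rangle\to0$, summation gives $|\langle\tau_t\rangle|\le Ct^{-a}$. The lemma follows. ∎

From now on $c_0=a/(2d+4)$ and $s_r=[r^{1-c_0}]$.

**Lemma 3.2.** *For all $r$ and $h$, we have $\|P_{s_r}\mathcal T_rP_{s_r}h\|_\infty\le Cr^{-c_0}\|h\|_{(r)}$.*

*Proof.* We may assume that $r$ is large. Put $s=s_r$, $t=[r^{1/2}]$, $u=[t^{1-a}]$ and $G=P_sh$. By (2.1),
$$M:=\|G\|_\infty+s\|\nabla G\|_\infty\le C(r/s)^{d/2}\|h\|_{(r)}.$$
Let $F=\mathcal T_tG$, so that $\|F\|_{(t)}\le CM$. For each $x_0$,
$$F-\tau_tG=\mathcal T_t(G-G(x_0))-\tau_t(G-G(x_0)).$$
Estimating this on $B(x_0,t)$ by (2.2), we find $\|F-\tau_tG\|_{(t)}\le CMt/s$. Minkowski's inequality gives
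$$\|P_u(\tau_tG)-(P_u\tau_t)G\|_{(t)}\le CMu/s.$$
With Lemma 3.1 we obtain $\|P_uF\|_{(t)}\le CMr^{-a/2}$. Then, by (2.7),
$$\|(\Gamma_r-\Gamma_t)F\|_{(t)}\le C\log r\,\|P_uF\|_{(t)}+C(u/t)^{2m}M\le CMr^{-a/2}\log r.$$
By (2.5), $P_s\mathcal T_rG=P_s\big(P_uF-\mathcal T_r(\Gamma_r-\Gamma_t)F\big)$. Hence
$$\|P_s\mathcal T_rG\|_\infty\le C(r/s)^dr^{-a/2}\log r\,\|h\|_{(r)}\le Cr^{-c_0}\|h\|_{(r)}.\qquad∎$$

**Proposition 3.3.** *Let $\sigma\in(0,1)$ and $M\ge1$. There are $J$ and $C$, independent of $T$, such that for $r=[T^\sigma]$, $K=\Gamma_T-\Gamma_r$ and $\widetilde{\mathcal T}=\mathcal T_{r,r^2}$,*
$$\Big\|\mathcal T_T-\sum_{j<J}(-\widetilde{\mathcal T}K)^j\widetilde{\mathcal T}\Big\|_{(r)}\le CT^{-M}.\tag{3.1}$$
*Moreover, for every $\sigma>0$,*
$$\|\mathcal T_T\|_{(1)}\le C_\sigma T^\sigma.\tag{3.2}$$

*Proof.* Split both factors $K$ in $K\mathcal T_rK$ as $P_{s_r}K+(1-P_{s_r})K$. Lemma 3.2 and (2.7) give
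$$\|K\mathcal T_rK\|_{(r)}\le Cr^{-c_0}\log^22T.$$
Therefore $\|(\mathcal T_rK)^2\|_{(r)}\le CT^{-c_0\sigma/2}$. Iterating (2.5),
$$\mathcal T_T=\sum_{j<J}(-\mathcal T_rK)^j\mathcal T_r+(-\mathcal T_rK)^J\mathcal T_T.$$
Since $\|\mathcal T_T\|_{(r)}\le CT^{d/2}$, the last term has norm at most $CT^{-M}$ for a large even $J=J(\sigma,M)$. By Lemma 2.1, replacing $\mathcal T_r$ by $\widetilde{\mathcal T}$ in the sum costs at most $Ce^{-cr}\log^J2T$. This proves (3.1).

It follows that $\|\mathcal T_T\|_{(r)}\le C\log^J2T$, and so $\|\mathcal T_T\|_{(1)}\le Cr^{d/2}\log^J2T$. As $\sigma$ is arbitrary, (3.2) follows. ∎

**Corollary 3.4.** *There are fields $\Psi$ and $\tau=A^\circ(I+\Psi)$ such that, with $c_*=a/2$,*
$$\|\tau-\tau_T\|_{(1)}+\|\Psi-D\chi_T\|_{(1)}\le CT^{-c_*},\qquad\|P_s\tau\|_\infty\le Cs^{-c_*}.$$
*Also $\|P_s\Psi\|_\infty\to0$ as $s\to\infty$.*

*Proof.* Lemma 3.1, (2.6) and (3.2) give $\|K_T\tau_T\|_{(1)}\le CT^{-a}$. Apply (3.2) and the bound on $\Gamma_{2T}$ to the identities
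$$\tau_{2T}-\tau_T=-\mathcal T_{2T}K_T\tau_T,\qquad D\chi_{2T}-D\chi_T=-K_T\tau_T-\Gamma_{2T}(\tau_{2T}-\tau_T).$$
Summing over $T$ gives the first estimate. The second follows by writing $\tau=\tau_s+(\tau-\tau_s)$ and using Lemma 3.1. The last assertion holds because $\|P_sD\chi_T\|_\infty\le C_Ts^{-m}$. ∎

## 4 Estimates of correctors

We first reduce Theorem 1.1 to the estimate
$$\|P_s\tau\|_\infty\le Cs^{-\gamma}.\tag{4.1}$$
Corollary 3.4 gives (4.1) with $\gamma=c_*$. Since $\langle\tau\rangle=0$, it is always enough to bound $\operatorname{osc}P_s\tau$. Since $q=\tau+\widehat A\Psi$, estimate (1.4) implies (4.1).

**Lemma 4.1.** *Suppose that (4.1) holds for some $\gamma>0$. Then (1.4) holds and $D^*q=0$. There are functions $\chi^{(s)}$ and $\Theta^{(s)}_{\alpha\alpha'}=-\Theta^{(s)}_{\alpha'\alpha}$, $|\alpha|=|\alpha'|=m$, such that*
$$D\chi^{(s)}=Q_s\Psi,\qquad\sum_{\alpha'}\partial^{\alpha'}\Theta^{(s)}_{\alpha\alpha'}=Q_sq^\alpha,$$
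$$\|\nabla^l\chi^{(s)}\|_{(1)}+\|\nabla^l\Theta^{(s)}\|_{(1)}\le Cs^{m-l-\gamma}\qquad(0\le l\le m).\tag{4.2}$$
*For $s\ge2$, (4.2) also holds in $L^\infty$.*

*Proof.* Set $\chi^{(s)}=-\mathcal L_0^{-1}D^*Q_s\tau$. Letting $T\to\infty$ in $Q_sD\chi_T=-Q_s\Gamma_T\tau_T$, with the help of (2.6), gives $D\chi^{(s)}=Q_s\Psi$. It follows that $D^*Q_sq=D^*Q_s\tau+\mathcal L_0\chi^{(s)}=0$. Now set
$$\Theta^{(s)}_{\alpha\alpha'}=(-1)^m(D^*D)^{-1}\big(\partial^{\alpha'}Q_sq^\alpha-\partial^\alpha Q_sq^{\alpha'}\big).$$
The required identity follows from $D^*Q_sq=0$.

For $s\ge2$, the multipliers that produce $\nabla^l\chi^{(s)}$ and $\nabla^l\Theta^{(s)}$ from $Q_s\tau$ may be cut off to $|\xi|\approx1/s$. Their kernels then have $L^1$ norm at most $Cs^{m-l}$. For $s=1$ they may be cut off near $\xi=0$. They are then bounded on $L^2$, with kernels that decay rapidly away from the origin, so they are bounded in $\|\cdot\|_{(1)}$. This proves (4.2). Finally, $P_s\Psi=\sum_{s'>s}Q_{s'}\Psi$ and $q=\sum_sQ_sq$ by Corollary 3.4. These identities give (1.4) and $D^*q=0$. ∎

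For $l>m-\gamma$ the series $\sum_s\nabla^l\chi^{(s)}$ converges in $S^2_1$. This yields a corrector $\chi$ with the bounds stated in Theorem 1.1. It remains to prove (4.1) with the asserted exponents.

*Proof of Theorem 1.1(i).* Apply (3.1) to the constant field $I$. Write $K=\int K(z)\mathsf S_z\,dz$, where $\mathsf S_zF=F(\cdot-z)$. Up to sign, the $j$-th term is the integral over $z=(z_1,\dots,z_j)$ of
$$F_z=\widetilde{\mathcal T}K(z_1)\mathsf S_{z_1}\widetilde{\mathcal T}\cdots K(z_j)\mathsf S_{z_j}\widetilde{\mathcal T}I,\qquad\|F_z\|_{(r)}\le C\prod_i|K(z_i)|.$$
Let $U$ be a unit lattice cube. By Lemma 2.1, each entry of $(\phi_{1/2}1_U)*F_z$ is of the form $F_\Phi$, where $\Phi$ is supported in $j+1$ balls of radius $C_Jr^2$. These balls are covered by $\mathsf n\le Cr^{2d}$ unit balls, whatever their mutual distances. Moreover,
$$\sup|F_\Phi|\le Cr^{d/2}\sup_U|\phi_{1/2}|\prod_i|K(z_i)|.$$
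Apply (S$_\beta$), sum over $U$, integrate in $z$, and use $P_s=P_sP_{1/2}$. Together with Corollary 3.4 this gives
$$\operatorname{osc}P_s\tau\le Cr^{d/2+2d\kappa}(\log2T)^Js^{-\beta}+Cr^{d/2}T^{-M}+CT^{-c_*}.$$
Take $M=d+c_*$ and $T=s^\iota$, where $\iota$ is an integer with $\iota c_*\ge\beta$. Since $r\le s^{\iota\sigma}$, a sufficiently small $\sigma$ gives (4.1) for any prescribed $\gamma<\beta$. ∎

*Proof of Theorem 1.1(ii).* Suppose that (4.1) holds with $c_*\le\gamma<\beta$. We prove it with $\gamma'=\min(\beta,\gamma+\delta)$, where
$$\delta=\tfrac13c_0\min(1,\,2m-\beta,\,c_*).$$
Finitely many such steps reach $\beta$. Fix $\sigma>0$ with $\sigma\le\delta$ and $\sigma\beta\le\delta/2$.

*Step 1: the increments are small on average.* By (2.6), $\|K_tQ_{s'}\tau\|_{(1)}\le C(s'/t)^{2m}s'^{-\gamma}$. Since $\gamma<2m$, the field $G_T=\sum_{t\ge T}K_t\tau$ satisfies
$$\|G_T\|_{(1)}\le CT^{-\gamma},\qquad\|(1-P_s)G_T\|_{(1)}\le C(s/T)^{2m-\gamma}T^{-\gamma}\quad(s\le T).$$
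Let $R\to\infty$ in $\tau_R-\tau_T=-\mathcal T_T(\Gamma_R-\Gamma_T)\tau_R$, using (2.7) and Corollary 3.4. This gives $\tau-\tau_T=-\mathcal T_TG_T$. Apply Lemma 3.2 to the part $P_{s_T}G_T$, and (3.2) to the rest. We obtain
$$\|\tau-\tau_T\|_{(1)}\le CT^{\sigma-\gamma},\qquad\|P_{s_T}(\tau-\tau_T)\|_\infty\le CT^{-\gamma-2\delta}.\tag{4.3}$$

*Step 2: the increments are almost local.* Put $s=2s_{2T}$ and $F_T=P_s(\tau_{2T}-\tau_T)$. By (4.3), $\|F_T\|_\infty\le CT^{-\gamma-2\delta}$. For $\ell\ge4T$ set
$$F_{T,\ell}=(\phi_s1_{B_\ell})*(\mathcal T_{2T,\ell}-\mathcal T_{T,\ell})I.$$
By Lemma 2.1, its entries come from even observables supported in $B_{4\ell}$, and for every $M$,
$$\|F_{T,\ell}-F_T\|_\infty\le C_MT^{d/2}(T/\ell)^M.$$
Let $\ell_j=2^{j+2}T^{1+\sigma}$. For large $M$, the $j$-th term of
$$F_T=F_{T,\ell_0}+\sum_{j\ge1}(F_{T,\ell_j}-F_{T,\ell_{j-1}})$$
is bounded by $C2^{-j(\beta+1)}T^{-\gamma-2\delta}$. Condition (L$_\beta$) implies (L$_{\gamma'}$), because both are trivial for $\ell\ge R$. Hence, for all $R$,
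$$\operatorname{osc}P_RF_T\le CT^{-\gamma-2\delta}(T^{1+\sigma}/R)^{\gamma'}\le CT^{-\delta/2}R^{-\gamma'}.$$
The same argument applied to $P_{1/2}\tau_1$ gives $\operatorname{osc}P_R\tau_1\le CR^{-\gamma'}$.

*Step 3: summation.* For $R\ge4$, let $T_*$ be the largest scale with $4s_{T_*}\le R$. Then $T_*\ge cR^{1+c_0}$, and
$$P_R\tau=P_R\tau_1+\sum_{T<T_*}P_RF_T+P_R(\tau-\tau_{T_*}).$$
By (4.3), the last term is at most $CR^{-(1+c_0)(\gamma-\sigma)}\le CR^{-\gamma-\delta}$. Step 2 bounds the oscillation of the other terms by $CR^{-\gamma'}$ in total. ∎

## 5 Convergence rates

Write $\Omega_t=\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)<t\}$ and $G^\varepsilon=G(\cdot/\varepsilon)$. Let $\eta$ be a standard mollifier supported in the unit ball. In this section $s$ runs over the powers of $2$ from $1$ to $s_*=[1/\varepsilon]$. For $h\in L^2(\Omega)\cap H^1_{\rm loc}(\Omega)$ and $t=\varepsilon s$, put
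$$h_s=\eta_t*(h1_{\Omega\setminus\Omega_{2t}}),\qquad a_s=t\|\nabla h\|_{L^2(\Omega\setminus\Omega_t)},\qquad b_s=\|h\|_{L^2(\Omega_{4t})}.$$
Note that $h_s$ vanishes on $\Omega_t$. Our two-scale correction is
$$w=\varepsilon^m\sum_s(\chi^{(s)})^\varepsilon h_s\in H^m_0(\Omega).$$

For $U\subset\Omega$, let $U^t$ be its $t$-neighbourhood in $\Omega$. The Cauchy–Schwarz inequality and Fubini's theorem give
$$\|G^\varepsilon t^j\nabla^jh_s\|_{L^2(U)}\le C\|G\|_{(1)}\|h\|_{L^2(U^t)}.\tag{5.1}$$
Say that $F$ is *of type $s$* if $\|F\|_{L^2(\Omega\setminus\Omega_{3t})}\le Ca_s$ and $\|F\|_{L^2(\Omega_{3t})}\le Cb_s$. In $\Omega\setminus\Omega_{3t}$ we have $h_s=\eta_t*h$, so one derivative can be placed on $h$. Therefore $h-h_s$ is of type $s$. So is $G^\varepsilon t^j\nabla^jh_s$, if $j\ge1$ and $\|G\|_{(1)}\le C$.

**Lemma 5.1.** *Assume (1.4). For $\varphi\in H^m_0(\Omega)$, let*
$$\mathcal R(\varphi)=\int_\Omega\big(A^\varepsilon(h+Dw)-\widehat Ah\big)\cdot D\varphi.$$
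*Then*
$$|\mathcal R(\varphi)|\le C\sum_ss^{-\gamma}\Big(a_s\|D\varphi\|_{L^2(\Omega)}+b_s\|D\varphi\|_{L^2(\Omega_{3\varepsilon s})}\Big)+C\varepsilon^\gamma\|h\|_{L^2(\Omega)}\|D\varphi\|_{L^2(\Omega)}.$$

*Proof.* Leibniz's rule gives $Dw=\sum_s\big((Q_s\Psi)^\varepsilon h_s+E_s\big)$. Here $E_s$ consists of terms $\varepsilon^j(\nabla^{m-j}\chi^{(s)})^\varepsilon\nabla^jh_s$ with $j\ge1$. By (4.2), $s^\gamma E_s$ is of type $s$. Since $A^\circ=q-A\Psi$, we have
$$\begin{aligned}A^\varepsilon(h+Dw)-\widehat Ah={}&\sum_s(Q_sq)^\varepsilon h_s+(A^\circ)^\varepsilon(h-h_1)+\sum_sA^\varepsilon E_s\\&+\sum_{s\ge2}(Q_sq-AQ_s\Psi)^\varepsilon(h_1-h_s)+(P_{s_*}q-AP_{s_*}\Psi)^\varepsilon h_1.\end{aligned}$$
In the fourth term the coefficient is bounded by $Cs^{-\gamma}$, and $|h_1-h_s|\le|h-h_1|+|h-h_s|$. In the fifth it is bounded by $C\varepsilon^\gamma$. Thus all terms but the first satisfy the asserted bound. For the first, Lemma 4.1 gives
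$$(Q_sq^\alpha)^\varepsilon h_s=\sum_{\alpha'}\partial^{\alpha'}\big(\varepsilon^m(\Theta^{(s)}_{\alpha\alpha'})^\varepsilon h_s\big)+\widetilde E_s^\alpha,$$
with $s^\gamma\widetilde E_s$ of type $s$. By skew-symmetry, the sum contributes zero when it is integrated against $\partial^\alpha\varphi$ and summed over $\alpha$. ∎

*Proof of Theorem 1.2.* Normalize $\|u_0\|_{H^{m+1}}=1$ and take $h=Du_0$. Then $a_s\le C\varepsilon s$ and $b_s\le C(\varepsilon s)^{1/2}$. Put
$$\mathcal F=\sum_ss^{-\gamma}(\varepsilon s)^{1/2}.$$
We have $\varepsilon^\gamma\le C\sum_ss^{-\gamma}\varepsilon s\le C\mathcal E$. By the Cauchy–Schwarz inequality, $\mathcal F^2\le C\mathcal E$. The function $z=u_\varepsilon-u_0-w\in H^m_0$ satisfies $\int A^\varepsilon Dz\cdot D\varphi=-\mathcal R(\varphi)$. Hence
$$\|D(u_\varepsilon-u_0-w)\|_{L^2(\Omega)}\le C\mathcal F.\tag{5.2}$$
By (4.2) and (5.1), $\|w\|_{H^{m-1}}\le C\sum_ss^{-\gamma}\varepsilon s\le C\mathcal E$. It remains to bound $z$ in $H^{m-1}$.

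Let $\|F\|_{H^{1-m}(\Omega)}=1$, and let $v_\varepsilon,v_0\in H^m_0$ solve the adjoint problems with right-hand side $F$. Then
$$\|Dv_0\|_{L^2(\Omega_t)}+t\|\nabla Dv_0\|_{L^2(\Omega\setminus\Omega_t)}\le Ct^{1/2}\qquad(t>0).\tag{5.3}$$
For smooth $\Omega$ this follows from the classical $H^{m+1}$ estimate. For Lipschitz $\Omega$ and $A=A^*$ it is the estimate for the homogenized system in [23, Section 9], based on [15].

Construct $w^*$ from $A^*$ and $h^*=Dv_0$, and put $z^*=v_\varepsilon-v_0-w^*$. Lemma 5.1 and (5.3) give $\|Dz^*\|_{L^2}\le C\mathcal F$. Only scales with $\varepsilon s<3t$ contribute to $w^*$ on $\Omega_{3t}$. Thus (4.2), (5.1) and (5.3) give
$$\|D(v_0+w^*)\|_{L^2(\Omega_{3t})}\le Ct^{1/2},\qquad\|D(v_0+w^*)\|_{L^2(\Omega)}\le C.$$
Now
$$\langle F,z\rangle=\int A^\varepsilon Dz\cdot Dv_\varepsilon=\int A^\varepsilon Dz\cdot Dz^*-\mathcal R(v_0+w^*).$$
By (5.2) and Lemma 5.1, this is at most $C\mathcal F^2+C\mathcal E\le C\mathcal E$ in absolute value. Duality gives (1.5). ∎

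## 6 Polytopal quasicrystals

Let $\mathcal N$ be a finite set of pairwise non-parallel vectors containing a normal to each facet of the $W_j$. Let $\mathcal P$ be the family of convex polytopes in a fixed large ball whose facets are orthogonal to elements of $\mathcal N$. For each complete flag of subspaces of $\mathbb R^N$ formed by intersecting hyperplanes $\nu^\perp$, $\nu\in\mathcal N$, fix an adapted orthogonal basis $v_1,\dots,v_N$. We call it a *frame*. There are finitely many frames, and they can be taken algebraic if $\mathcal N$ is.

Uniformly for $W\in\mathcal P$,
$$|\widehat{1_W}(\xi)|\le C\sum_{\rm frames}\prod_{i=1}^N(1+|\xi\cdot v_i|)^{-1}\tag{6.1}$$
(see [9]). Indeed, let $\xi_G$ be the projection of $\xi$ on the direction space of a face $G$. If $|\xi_G|\ge1$, the divergence theorem bounds the integral of $e^{-2\pi i\xi\cdot y}$ over $G$ by $C|\xi_G|^{-1}$ times the sum of the moduli of the integrals over the facets of $G$. Iterate this, and use the trivial bound once $|\xi_G|<1$, when the remaining factors in (6.1) are comparable to $1$.

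The arithmetic input is the following condition. For every frame and every $\sigma>0$,
$$|k'|^\beta\prod_i(1+|k''\cdot v_i|)\ge c_\sigma|k|^{-\sigma}\qquad(k\in\Lambda^*\setminus\{0\},\ |k'|\le1).\tag{6.2}$$

**Lemma 6.1.** *For fixed $\mathcal N$, condition (6.2) holds with $\beta=d$ for almost every $\Lambda$. If $\Lambda$ and $\mathcal N$ are algebraic, it holds with $\beta=d_*$.*

*Proof.* Call $k$ *exceptional* if $|k'|\le1$ and the left side of (6.2) is less than $|k|^{-\sigma}$. As $k'\ne0$ for $k\neq0$, it suffices to show that there are finitely many exceptional points.

Write $\Lambda^*=\mathsf g\mathbb Z^{d+N}$, with $\mathsf g$ in a relatively compact open subset of the general linear group. For $p\in\mathbb Z^{d+N}\setminus\{0\}$ we have $|\mathsf gp|\approx|p|$, and the distribution of $\mathsf gp$ has density at most $C|p|^{-d-N}$. For $\beta=d$, the exceptional vectors of length comparable to $|p|$ fill a volume at most $C|p|^{-\sigma}\log^N(2|p|)$. The product of these two bounds is summable in $p$. The Borel–Cantelli lemma proves the first claim.

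For the second we use Schmidt's subspace theorem [17]. It states that if $L_1,\dots,L_j$ are independent linear forms in $j$ variables with algebraic coefficients, then the nonzero integer solutions of $|L_1(p)\cdots L_j(p)|<|p|^{-\sigma}$ lie in finitely many proper rational subspaces.

Suppose that there are infinitely many exceptional points. Let $V$ be a subspace of least dimension that is spanned by points of $\Lambda^*$ and contains infinitely many of them. Its projection to $\mathbb R^d$ has dimension $d_V\ge d_*$, by the definition of $d_*$. Choose $d_V$ coordinates of $k'$ and $\dim V-d_V$ of the forms $k''\cdot v_i$ that together form a basis of the dual of $V$. At an exceptional point their product is less than $|k|^{-\sigma}$ in absolute value. The subspace theorem, applied to $\Lambda^*\cap V$, contradicts the minimality of $V$. ∎

**Lemma 6.2.** *Assume (6.2) with $0<\beta\le d$, and let $\gamma<\beta$. Let $\varphi$ be a Schwartz function with $\hat\varphi$ supported in $\overline{B_1}$. Uniformly in $x$, $y$, $W\in\mathcal P$ and $R\ge1$,*
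$$\Big|\sum_{\lambda\in\Lambda}\varphi_R(x-\lambda')1_W(y-\lambda'')-\frac{|W|}{\operatorname{covol}\Lambda}\int\varphi\Big|\le CR^{-\gamma}.\tag{6.3}$$

*Proof.* We may assume $R\ge2$. Let $1\le H_i\le H$. We claim that the box $\{|k'|\le1/R,\ |k''\cdot v_i|\le H_i\}$ contains at most $CH^\sigma R^{-\beta}\prod_iH_i$ nonzero points of $\Lambda^*$. Put $X=cR^\beta H^{-\sigma}$, with $c$ small.

- If $X\le1$, the trivial bound $C\prod H_i$ suffices.
- If $X\ge\prod H_i$, then (6.2) excludes all nonzero points.
- Otherwise choose $1\le H_i'\le H_i$ with $\prod H_i'=X$, and cover the box by $C\prod H_i/X$ boxes with sides $H_i'$ in the variables $k''\cdot v_i$. By (6.2) applied to differences, each contains at most one point.

This proves the claim. With (6.1) and a dyadic decomposition it gives
$$\sum_{0<|k'|\le1/R,\ |k''|\le H}|\widehat{1_W}(k'')|\le CH^{2\sigma}R^{-\beta}.$$
Let $\eta_h$ be a mollifier in $\mathbb R^N$ on the scale $h=R^{-d}$. Poisson summation now proves (6.3) with $1_W*\eta_h$ in place of $1_W$, with error $Ch^{-2\sigma}R^{-\beta}$.

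To remove the mollifier, note that $|1_W-1_W*\eta_h|\le\sum_i1_{Z_i}*\eta_h$. Here the $Z_i$ are boundedly many slabs of volume at most $Ch$ around the facets, and they belong to $\mathcal P$ after the ball is enlarged. Also $|\varphi|\le\varphi^+$ for some Schwartz function $\varphi^+$ with spectrum in $\overline{B_1}$. One may take a rapidly convergent sum of translates of a single nonnegative function of this kind. The mollified estimate for $\varphi^+$ and the $Z_i$ bounds the difference by $Ch+Ch^{-2\sigma}R^{-\beta}$. Take $\sigma$ small. ∎

For an observable $\Phi$ and regular $y$, define the $\Lambda$-periodic lift
$$\mathbf F(x,y)=\Phi(\mathbf A(x+\cdot,y)).$$
Since $\Lambda''$ is dense, $\mathbf A(\cdot,y)$ agrees on any bounded set with a translate of $A$. Thus $\mathbf F$ is measurable, $|\mathbf F|\le\sup|F_\Phi|$, and $F_\Phi=\mathbf F(\cdot,y_0)$.

**Proposition 6.3.** *If (6.2) holds with $0<\beta\le d$, then $A$ satisfies (1.3), and* (S$_\gamma$) *for every $\gamma<\beta$.*

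*Proof.* By density and compactness, there is a ball $U\subset\mathbb R^d$ such that the $\Lambda$-translates of $U\times W_1$ cover $\mathbb R^{d+N}$. Put $\psi=1_{U\times W_1}/\sum_\lambda1_{U\times W_1}(\cdot-\lambda)$. Then
$$P_RF_\Phi(x_0)=\int_U\sum_\lambda\phi_R(x_0-x-\lambda')\,(\psi\mathbf F)(x,y_0-\lambda'')\,dx.$$
Let $\Phi$ be supported in $\mathsf n$ unit balls, and fix $x\in U$. As $y$ ranges over $W_1$, only $C\mathsf n$ lattice points influence $(\psi\mathbf F)(x,y)$. This function of $y$ is therefore constant on the cells cut out of $W_1$ by $C\mathsf n$ hyperplanes with normals in $\mathcal N$. There are at most $C\mathsf n^N$ cells, and they belong to $\mathcal P$. The points $y_0-\lambda''$ avoid their boundaries. Applying Lemma 6.2 to each cell proves (S$_\gamma$) with $\kappa=N$.

To prove (1.3), fix $0<\gamma<\beta$ and $0<a_1<\gamma/(2N)$. Apply Lemma 6.2 with $\varphi\ge0$, $R=L^{1/2}$, $y=0$, and with $W$ a translate of $L^{-a_1}W_1$ that contains $0$. For large $L$ the sum is at least $cL^{-a_1N}$, while the terms with $|x-\lambda'|>L$ are negligible. So for every $x$ there is $\lambda\in\Lambda$ with
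$$|x-\lambda'|\le L,\qquad|\lambda''|\le CL^{-a_1}.\tag{6.4}$$
With $z=x-\lambda'$ we have $\Delta_{xz}A=\mathbf A(\cdot+z,y_0-\lambda'')-\mathbf A(\cdot+z,y_0)$. Only lattice points $\tilde\lambda$ for which $y_0-\tilde\lambda''$ is within $CL^{-a_1}$ of some $\partial W_j$ contribute to this difference. Lemma 6.2, applied to slabs with $R=L$, gives
$$\|\Delta_{xz}A\|_{S^2_L}^2\le C(L^{-a_1}+L^{-\gamma}).\qquad∎$$

*Proof of Theorem 1.3.* Combine Lemma 6.1 and Proposition 6.3 with Theorems 1.1(i) and 1.2. Note that $d_*=1$ exactly when two rationally independent frequencies are parallel. ∎

## 7 Quadratic quasicrystals

### 7.1 Local observables

We work in the coordinates of the definition. This is harmless, since the argument below applies to any Schwartz kernel in place of $\phi$. The data are algebraic, so (1.3) holds by Section 6. The dual lattice again consists of pairs $(k,k^\star)$, with $k$ in a finitely generated subgroup of $\mathbb K^d$. We use the norm inequality
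$$|a|\,|a^\star|\ge c\quad\text{for all }a\ne0\text{ in a fixed finitely generated subgroup of }\mathbb K.\tag{7.1}$$
In particular, $|k'||k''|\ge c$ on $\Lambda^*\setminus\{0\}$.

**Proposition 7.1.** *A quadratic quasicrystal satisfies* (L$_1$). *If it is centrosymmetric, it satisfies* (L$_2$).

*Proof.* Let $\Phi$ be an even observable supported in $B_\ell$, with lift $|\mathbf F|\le1$. Let $\mathcal H(x,\ell)$ be the family of hyperplanes $\nu\cdot(y-\lambda'')=0$ with $\nu\in\mathcal N\subset\mathbb K^d$ and $|\lambda'-x|\le C_1\ell$. For large $C_1$ its cells are bounded, and $\mathbf F(x,\cdot)$ is constant on each of them. By (7.1), parallel members of $\mathcal H(x,\ell)$ are at least $c/\ell$ apart.

*Step 1: Fourier coefficients.* Write $\nabla_y\mathbf F=\sum_\nu\nu\,\mu_\nu$, where the $\Lambda$-periodic measure $\mu_\nu$ records the jumps across the hyperplanes orthogonal to $\nu$. Its total variation per period is at most $C\ell$. Since $2\pi ik''\widehat{\mathbf F}(k)=\sum_\nu\nu\,\hat\mu_\nu(k)$, we get for $k\ne0$
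$$|\widehat{\mathbf F}(k)|\le C\ell/|k''|\le C\ell|k'|.$$

Suppose now that $A$ is centrosymmetric. Then $\mathbf F(-x,-y)=\mathbf F(x,y)$ a.e. Each $\mu_\nu$ is therefore odd, and $\hat\mu_\nu(0)=0$. We claim that $|\hat\mu_\nu(k)|\le C\ell^2|k'|$.

If $k''$ is not parallel to $\nu$, some $v$ in a fixed basis of $\nu^\perp\cap\mathbb K^d$ has $v\cdot k''\ne0$. By (7.1), $|v\cdot k''|\ge c/|k'|$. Within each hyperplane the jump is piecewise constant, and its discontinuities lie on the other hyperplanes. So the derivative of $\mu_\nu$ in the direction $(0,v)$ is a measure of total variation at most $C\ell^2$ per period. The claim follows in this case.

If $k''$ is parallel to $\nu$, then at a point $(x,y)$ carrying $\mu_\nu$ there is $\lambda$ with $k''\cdot(y-\lambda'')=0$ and $|x-\lambda'|\le C_1\ell$. As $k\cdot\lambda\in\mathbb Z$,
$$e^{-2\pi ik\cdot(x,y)}=e^{-2\pi ik'\cdot(x-\lambda')}=1+O(\ell|k'|).$$
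The claim now follows from $\hat\mu_\nu(0)=0$.

We have thus shown that
$$|\widehat{\mathbf F}(k)|\le C(\ell|k'|)^\beta\qquad(k\neq0),\tag{7.2}$$
with $\beta=1$ in general and $\beta=2$ in the centrosymmetric case.

*Step 2: pointwise bounds.* Let $R\ge\ell$ and $\varphi\in C_c^\infty(B_1)$. Let $G$ be the convolution of $\mathbf F$ with $\varphi_R$ in the variable $x$. Then $G(x,\cdot)$ is constant on the cells of $\mathcal H(x,2R)$. By periodicity we may take $|x|\le C$.

The vertices $y$ of a cell lie in a fixed finitely generated subgroup of $\mathbb K^d$ and satisfy $|y^\star|\le CR$. The same is true of the barycentre $y_c$ of $d+1$ affinely independent vertices, which is an interior point. By (7.1), $y_c$ is at distance at least $c/R$ from every hyperplane of the family. So the value of $G(x,\cdot)$ on the cell equals that of its mollification $G*_y\eta_{c/R}$ at $(x,y_c)$. Expanding this smooth function in a Fourier series, we get
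$$\Big|G(x,y)-\widehat{\mathbf F}(0)\int\varphi\Big|\le C\sum_{k\ne0}(\ell|k'|)^\beta\big(1+R|k'|+|k''|/R\big)^{-2d-3}\le C(\ell/R)^\beta.$$
The last inequality holds because the points $(Rk',k''/R)$ are uniformly separated. The constant involves finitely many derivatives of $\varphi$. Decomposing $\phi$ by a smooth partition of unity gives (L$_\beta$). ∎

*Proof of Theorem 1.4(i) and (ii).* Apply Theorem 1.1(ii), with $\beta=1$ and with any $\beta<2$ respectively, and then Theorem 1.2. ∎

### 7.2 The classical tilings

Let $\zeta=e^{2\pi i/5}$. For $p\in\mathbb Z^5$ put
$$p'=\sum_{j=0}^4p_j\zeta^j,\qquad p''=\sum_{j=0}^4p_j\zeta^{2j},\qquad\operatorname{ind}p=\sum_{j=0}^4p_j.$$
Let $V_i$ be the convex hull of $\{v'':v\in\{0,1\}^5,\ \operatorname{ind}v=i\}$, a regular pentagon for $1\le i\le4$. By de Bruijn [8], the Penrose tiling with regular parameter $y$ has as vertices the points $p'$ with $i=\operatorname{ind}p\in\{1,2,3,4\}$ and $p''-y\in V_i$. Its tiles are the projections of the unit squares whose four corners are so selected.

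Take $\Lambda=\{(p',p''):\operatorname{ind}p=0\}$. In the bases $(1,\zeta)$ and $(1,\zeta^2)$ it has the quadratic form required, with $\mathbb K=\mathbb Q(\sqrt5)$. Writing $p=\lambda+ie_0$, the selection rule becomes $y-\lambda''\in i-V_i$, and this pentagon has its vertices in $\Lambda''$. The window of a tile is an intersection of $\Lambda''$-translates of these pentagons. So any assignment of fields to the ten oriented rhombi that satisfies (1.2) is a quadratic quasicrystal.

The map $p\mapsto(1,\dots,1)-p$ sends the tiling with parameter $y$, reflected in the origin, to the tiling with parameter $-y$. Hence fields that are even about the centres of their tiles give a centrosymmetric quasicrystal.

The Ammann–Beenker and icosahedral tilings arise in the same way from $\mathbb Z^4$ and $\mathbb Z^6$, with $\mathbb K=\mathbb Q(\sqrt2)$ and $\mathbb Q(\sqrt5)$ and with the projected unit cube as window [4]. The same reflection applies after a shift of the origin in $\mathbb R^d$.

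### 7.3 The logarithmic lower bound

*Proof of Theorem 1.4(iii).* The function $b$ has the form (1.6), with the single window $W=1-V_1$ and with $a_1$ the indicator function of a disc. Write $\hat F(\xi)=\langle Fe^{-2\pi i\xi\cdot x}\rangle$ for $F\in APW^2$.

*Step 1: resonant frequencies.* Let $\nu\in\mathbb K^2$ be normal to an edge of $W$, and let $\vartheta=(1+\sqrt5)/2$. Replace $\nu$ by a suitable integer multiple. Then, in the coordinates of Section 7.1,
$$k_j=(\vartheta^{-j}\nu^\star,(-\vartheta)^j\nu)\in\Lambda^*\qquad(j\ge0).$$
Return to Euclidean coordinates. We have $k_j'=|k_j'|\omega$ for a fixed unit vector $\omega$, with $|k_j'|\approx\vartheta^{-j}$ and $|k_j''|\approx\vartheta^j$. A regular pentagon has no parallel edges. So the length of its section orthogonal to $k''_j$ is a piecewise linear function with exactly one jump, and $|\widehat{1_W}(k_j'')|\approx1/|k_j''|$ for large $j$. The standard formula for Fourier–Bohr coefficients [4] gives
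$$|\hat b(k_j')|=\frac{|\hat a_1(k_j')|\,|\widehat{1_W}(k_j'')|}{\operatorname{covol}\Lambda}\ge c|k_j'|\qquad(j\ge j_0).$$

*Step 2: the corrector.* For complex $|t|\le1/2$, regard the equation as a real system with two components. The hypotheses of Theorem 1.1(ii) hold with $\beta=1$, uniformly in $t$. Hence $\|P_s\Psi^t\|_\infty\le C/s$, and so $|\widehat{\Psi^t}(\xi)|\le C|\xi|$ for $|\xi|\le1/2$.

The fields $\nabla\chi_T^t$ depend holomorphically on $t$ and converge uniformly by Corollary 3.4. Therefore
$$f_j(t)=\omega\cdot\widehat{\Psi^t}(k_j')\omega\,/\,|k_j'|$$
is holomorphic and bounded uniformly in $j\ge j_0$, with $f_j(0)=0$. Differentiating the equation for $\chi_T^t$ at $t=0$ and letting $T\to\infty$ gives $f_j'(0)=-\hat b(k_j')/|k_j'|$. By Step 1 and Cauchy's estimate, for each sufficiently small real $t\ne0$,
$$|\omega\cdot\widehat{\Psi^t}(k_j')\omega|\ge c|t|\,|k_j'|\qquad(j\ge j_0).\tag{7.3}$$
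Fix such a $t$ and write $\Psi=\Psi^t$.

*Step 3: finite averages.* Fix $\varphi\in C_c^\infty(\Omega)$ with $\int\varphi=1$. We claim that, for $k\in\Lambda^*$,
$$\int\varphi(x)\Psi(x/\varepsilon)e^{-2\pi ik'\cdot x/\varepsilon}dx=\widehat\Psi(k')+O\big((1+|k''|)\varepsilon^c\big).\tag{7.4}$$
Let $G=\Psi e^{-2\pi ik'\cdot x}$ and $H(x_0)=\int\varphi(x)G(x_0+x/\varepsilon)\,dx$. Given $x_0$, choose $\lambda$ by (6.4) with $L=[\varepsilon^{-1/2}]$, and put $z=x_0-\lambda'$. By (2.4) and Corollary 3.4, $\|\Delta_{x_0z}\Psi\|_{(L)}\le CL^{-c}$. Moreover,
$$e^{-2\pi ik'\cdot\lambda'}=e^{2\pi ik''\cdot\lambda''}=1+O(|k''|L^{-c}).$$
So $|H(x_0)-H(z)|\le C(1+|k''|)L^{-c}$. Also $|H(z)-H(0)|\le C\varepsilon L$. Since $\langle H\rangle=\widehat\Psi(k')$, the claim follows.

*Step 4: conclusion.* Take $f=0$ and $g=u_0=\omega\cdot x$. In Section 5 we then have $h_s=\omega$ near $\operatorname{supp}\varphi$ whenever $\varepsilon s\le c$. Hence $\nabla w=\Psi^\varepsilon\omega+O(\varepsilon)$ there. By (5.2) with $\gamma=1$,
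$$\|\nabla(u_\varepsilon-u_0)-\Psi^\varepsilon\omega\|_{L^2(\operatorname{supp}\varphi)}\le C\varepsilon^{1/2}.$$
Test the $\omega$-component against $E_j=\varphi e^{-2\pi ik_j'\cdot x/\varepsilon}$ and integrate by parts. The term in which the derivative falls on $\varphi$ is $O(\varepsilon|\log\varepsilon|)$, by part (i). With (7.4) we get
$$\frac{2\pi i|k_j'|}\varepsilon\int(u_\varepsilon-u_0)E_j=\omega\cdot\widehat\Psi(k_j')\omega+O(\vartheta^j\varepsilon^c).$$
By (7.3), there is $c'>0$ such that, for small $\varepsilon$,
$$\Big|\int(u_\varepsilon-u_0)E_j\Big|\ge c\varepsilon\qquad\text{for }j_0\le j\le c'|\log\varepsilon|.$$
For small $c'$, the frequencies $k_j'/\varepsilon$ in this range are at least $\varepsilon^{-1/2}$ apart. The $E_j$ therefore satisfy Bessel's inequality with a uniform constant. We conclude that $\|u_\varepsilon-u_0\|^2_{L^2(\Omega)}\ge c\varepsilon^2|\log\varepsilon|$. ∎

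## References

[1] S. Armstrong, A. Gloria, T. Kuusi, *Bounded correctors in almost periodic homogenization*, Arch. Ration. Mech. Anal. 222 (2016).

[2] S. Armstrong, T. Kuusi, J.-C. Mourrat, *The additive structure of elliptic homogenization*, Invent. Math. 208 (2017).

[3] S. Armstrong, Z. Shen, *Lipschitz estimates in almost-periodic homogenization*, Comm. Pure Appl. Math. 69 (2016).

[4] M. Baake, U. Grimm, *Aperiodic Order, Vol. 1*, Cambridge Univ. Press, 2013.

[5] Zs. Bartha, A. Telcs, *Quenched invariance principle for the random walk on the Penrose tiling*, Markov Process. Related Fields 20 (2014).

[6] G. Bouchitté, S. Guenneau, F. Zolla, *Homogenization of dielectric photonic quasi crystals*, Multiscale Model. Simul. 8 (2010).

[7] J. Bourgain, *On a homogenization problem*, J. Stat. Phys. 172 (2018).

[8] N. G. de Bruijn, *Algebraic theory of Penrose's non-periodic tilings of the plane I, II*, Indag. Math. 43 (1981).

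[9] L. Colzani, G. Gigante, G. Travaglini, *Trigonometric approximation and a general form of the Erdős Turán inequality*, Trans. Amer. Math. Soc. 363 (2011).

[10] A. Gloria, F. Otto, *The corrector in stochastic homogenization: optimal rates, stochastic integrability, and fluctuations*, arXiv:1510.08290.

[11] S. Grepstad, N. Lev, *Sets of bounded discrepancy for multi-dimensional irrational rotation*, Geom. Funct. Anal. 25 (2015).

[12] A. Haynes, A. Julien, H. Koivusalo, J. Walton, *Statistics of patterns in typical cut and project sets*, arXiv:1702.04041.

[13] H. Koivusalo, J. Lagacé, with M. Björklund and T. Hartnick, *Sharp density discrepancy for cut and project sets: an approach via lattice point counting*, arXiv:2401.01803.

[14] S. M. Kozlov, *Averaging of differential operators with almost periodic, rapidly oscillating coefficients*, Math. USSR-Sb. 35 (1979).

[15] W. Niu, Z. Shen, Y. Xu, *Convergence rates and interior estimates in homogenization of higher order elliptic systems*, J. Funct. Anal. 274 (2018).

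[16] W. Niu, Y. Wang, Y. Xu, J. Zhuge, *Quantitative estimates in quasiperiodic elliptic homogenization with arbitrary frequencies*, arXiv:2611.39294.

[17] W. M. Schmidt, *Diophantine Approximation*, Lecture Notes in Math. 785, Springer, 1980.

[18] Z. Shen, *Convergence rates and Hölder estimates in almost-periodic homogenization of elliptic systems*, Anal. PDE 8 (2015).

[19] Z. Shen, J. Zhuge, *Approximate correctors and convergence rates in almost-periodic homogenization*, J. Math. Pures Appl. 110 (2018).

[20] M. M. Skriganov, *Ergodic theory on SL(n), Diophantine approximations and anomalies in the lattice point problem*, Invent. Math. 132 (1998).

[21] T. A. Suslina, *Homogenization of the Dirichlet problem for elliptic systems: $L^2$-operator error estimates*, Mathematika 59 (2013).

[23] Y. Xu, W. Niu, *Convergence rates in almost-periodic homogenization of higher-order elliptic systems*, arXiv:1712.01744.

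[24] R. Zeller, P. H. Dederichs, *Elastic constants of polycrystals*, Phys. Status Solidi B 55 (1973).
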